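\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\sO}{\mathscr{O}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
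\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The resolution property and quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a separated $\bQ$-factorial noetherian scheme every coherent sheaf is a quotient of a vector bundle. We show that this fails for algebraic spaces, even when the singularities are quotients by a group of order two. We construct a smooth proper complex threefold whose symmetric square contains a rational curve on which every vector bundle is trivial. The corresponding quotient stack does have enough vector bundles, so the resolution property does not pass from a smooth proper Deligne--Mumford stack to its coarse moduli space. The proof compares two constraints on the second Chern character: an identity forced by the singularities along the diagonal, and an inequality of Bogomolov type on the threefold.
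\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A noetherian scheme, algebraic space or stack has the \emph{resolution property} if every coherent sheaf on it is a quotient of a vector bundle. This is the standard hypothesis under which algebraic $K$-theory can be computed from vector bundles. It also has a geometric meaning. Totaro proved that a normal noetherian stack with affine stabilizers has the resolution property if and only if it is the quotient stack of a quasi-affine scheme by some $GL_n$ \cite[Theorem 1.1]{Totaro}, and he asked whether the property holds for all separated algebraic spaces \cite[Question 1]{Totaro}.

There are two main sources of positive results. The first is low dimension. Surfaces were treated by Schr\"oer--Vezzosi, Gross and Mathur \cite{SV,Gross,Mathur}, and Mathur and Schr\"oer obtained resolutions away from codimension three \cite{MS}. The second, which works in all dimensions, is a supply of Cartier divisors. Separated factorial schemes have the resolution property by work of Borelli, Kleiman and Illusie (see \cite[\S 2]{Totaro}), and Brenner and Schr\"oer extended this to $\bQ$-factorial schemes \cite[1.3]{BS}. In particular, it holds for separated varieties with quotient singularities. By \cite[Theorem 1.2]{Totaro} it also holds for the smooth separated orbifolds which have these varieties as coarse spaces.

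Coarse moduli spaces and quotients by finite groups are, however, usually constructed as algebraic spaces. This leaves two natural cases of Totaro's question. Does a separated $\bQ$-factorial algebraic space have the resolution property? Does the coarse space of a smooth separated Deligne--Mumford stack have it, provided that the stack does? We answer both in the negative.

\begin{theorem}\label{main}
There is a smooth proper rational algebraic space $Z$ of dimension three over $\bC$ whose symmetric square $X=(Z\times Z)/C_2$ has the following properties.
\begin{enumerate}
\item $X$ is normal and proper, and its singularities are \'etale locally those of $\bA^3\times(\bA^3/\pm1)$. In particular, twice any Weil divisor is Cartier.
\item The smooth locus of $X$ contains a copy of $\bP^1$ to which every vector bundle on $X$ restricts trivially.
\item The ideal sheaf of a point of this curve is not a quotient of a vector bundle. Thus $X$ does not have the resolution property.
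\item The smooth proper stack $[(Z\times Z)/C_2]$, whose coarse space is $X$, has the resolution property.
\end{enumerate}
\end{theorem}

By Totaro's theorem, $X$ is therefore the geometric quotient of a smooth quasi-affine variety by a proper action of $GL_n$ with stabilizers of order at most two, but it is not the quotient of any quasi-affine scheme by a free action of a general linear group.

The stack and its coarse space have the same rational cohomology, so we need a finer way to tell their vector bundles apart. A bundle on the stack is an equivariant bundle on $Z\times Z$. If it comes from $X$, the involution acts as the identity along the diagonal. In \S\ref{squares} we show that this kills the normal component of the Atiyah class, and so restricts the second Chern character. That singularities impose conditions on Chern classes beyond the Hodge theoretic ones is a known phenomenon, which goes back to Bloch and to Barbieri-Viale and Srinivas; see \cite{AK}.

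In \S\ref{threefold} we construct $Z$. It combines two familiar non-projective examples: the Moishezon threefolds of Picard rank one obtained from a curve on a quadric surface, described in \cite{Kollar}, and Hironaka's blow-up of a nodal curve. The generator $\ell$ of $H^2(Z,\bZ)$ satisfies $\ell^3=0$, and $Z$ contains a smooth rational curve $C_0$ of degree zero. The condition from \S\ref{squares} then says that a bundle $E$ on $Z$ obtained by restriction from $X$ has $\ch_2(E)\cdot\ell=0$. In \S\ref{bundles} we prove that this is an extreme value.

\begin{proposition}\label{intro inequality}
Every vector bundle $E$ on $Z$ satisfies $\ch_2(E)\cdot\ell\leq0$. If equality holds, then $E|_{C_0}$ is trivial.
\end{proposition}

The idea of ruling out vector bundles through the equality case of the Bogomolov inequality is Voisin's. She used it to disprove the resolution property for certain non-algebraic complex tori \cite{Voisin}. Our threefold has effective divisors and unstable bundles, so we have to control a Harder--Narasimhan filtration along the curves where $Z$ differs from its projective model.

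Since $Z$ is not a scheme, part (4) of Theorem \ref{main} is not covered by the results recalled above. We prove it in \S\ref{stack}, using bundles of higher order frames. Parts (1)--(3) do not depend on that section.

All spaces are of finite type over $\bC$, and the cohomology of an algebraic space with constant coefficients is that of its analytification. We use Artin's theorem that analytification is an equivalence between proper algebraic spaces over $\bC$ and compact Moishezon spaces \cite[Theorem 7.3]{Artin}, together with GAGA for such spaces.

\section{Vector bundles on symmetric squares}\label{squares}

We first isolate the property which distinguishes bundles on a symmetric square among all equivariant bundles, and then translate it into cohomology.

\subsection{Equivariant bundles}

Let $Z$ be a smooth proper algebraic space. Write $\iota$ for the involution of $Z\times Z$ which exchanges the factors, and $\Delta\colon Z\to Z\times Z$ for the diagonal. The quotient $\Sym^2Z$ exists as a normal proper algebraic space \cite{KM}. The quotient map $q\colon Z\times Z\to\Sym^2Z$ is finite, and it is \'etale away from the diagonal. Near the diagonal, sums and differences of local coordinates linearize $\iota$. Hence $\Sym^2Z$ is \'etale locally $\bA^n\times(\bA^n/\pm1)$ there, where $n=\dim Z$.

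\begin{definition}
An \emph{equivariant bundle} on $Z\times Z$ is a vector bundle $F$ with an isomorphism $\theta\colon\iota^*F\to F$ such that $\theta\circ\iota^*\theta$ is the identity. We say that it is \emph{even} if the automorphism $\Delta^*\theta$ of $\Delta^*F$ is the identity.
\end{definition}

\begin{observation}\label{even}
Since $q\iota=q$ and $\iota\Delta=\Delta$, the pullback of a vector bundle on $\Sym^2Z$ is even. For a morphism $j\colon S\to Z$, the pullback of an even bundle along $j\times j$ is even.
\end{observation}

\subsection{The second Chern character of an even bundle}

Let $S$ be a smooth projective variety. We have $\Delta^*\Omega^1_{S\times S}=\Omega^1_S\oplus\Omega^1_S$. The difference map $(\omega_1,\omega_2)\mapsto\omega_1-\omega_2$ extends to a map of exterior algebras $\Delta^*\Omega^\bullet_{S\times S}\to\Omega^\bullet_S$. Together with restriction to the diagonal, it induces a ring homomorphism
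\[
\nu\colon\bigoplus_pH^p(S\times S,\Omega^p)\longrightarrow\bigoplus_pH^p(S,\Omega^p).
\]
By Hodge theory, these rings are the subrings of complex cohomology spanned by the classes of type $(p,p)$. From the definition,
\begin{equation}\label{nu}
\nu(\alpha\otimes\beta)=(-1)^p\alpha\beta\qquad\text{if $\beta$ has type $(p,p)$.}
\end{equation}

\begin{lemma}\label{atiyah}
If $F$ is an even bundle on $S\times S$, then $\nu(\ch_2F)=0$.
\end{lemma}

\begin{proof}
The Atiyah class $\at(F)\in H^1(S\times S,\Omega^1\otimes\End F)$ is natural, and $\ch_2F$ is a constant multiple of $\tr(\at(F)^2)$ \cite{Atiyah}. By naturality, $\at(F)$ is fixed by the involution induced by $\iota$ and $\theta$. Its restriction to the diagonal is a pair $(a_1,a_2)$ of classes in $H^1(S,\Omega^1_S\otimes\End\Delta^*F)$. The involution exchanges the two copies of $\Omega^1_S$, and it acts trivially on $\End\Delta^*F$ because $F$ is even. Thus $a_1=a_2$, and
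\[
\nu\big(\tr(\at(F)^2)\big)=\tr\big((a_1-a_2)^2\big)=0.\qedhere
\]
\end{proof}

\begin{example}
For a line bundle $M$ with first Chern class $m$, the bundle $M\boxtimes M$ is even, and indeed $\nu$ kills $(m\otimes1+1\otimes m)^2$. For a vector bundle $E$, the bundle $F=pr_1^*E\oplus pr_2^*E$ is equivariant, but $\nu(\ch_2F)=2\ch_2E$.
\end{example}

\begin{proposition}\label{obstruction}
Let $Z$ be a connected smooth proper algebraic space with $H^1(Z,\bQ)=0$. Suppose that $H^2(Z,\bQ)$ is spanned by the class $\ell$ of a line bundle, and that $\ell^2=0$. Let $\sF$ be a vector bundle on $\Sym^2Z$, and let $E$ be the restriction of $q^*\sF$ to $Z\times\{z\}$ for some $z\in Z(\bC)$. Then
\[
\int_S\ch_2(j^*E)=0
\]
for every morphism $j\colon S\to Z$ from a smooth projective surface.
\end{proposition}

\begin{proof}
The class $\ch_2(q^*\sF)$ is invariant under $\iota$. By the K\"unneth formula it therefore has the form
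\[
c\otimes1+1\otimes c+a\,\ell\otimes\ell,\qquad c\in H^4(Z,\bQ),\quad a\in\bQ.
\]
Restriction to $Z\times\{z\}$ shows that $c=\ch_2E$. On $S$, the class $j^*c$ has type $(2,2)$ and $j^*\ell$ has type $(1,1)$. By Observation \ref{even} we may apply Lemma \ref{atiyah} to $(j\times j)^*q^*\sF$. Formula (\ref{nu}) gives $2j^*c-a\,j^*\ell^2=0$, so $j^*c=0$.
\end{proof}

\section{The threefold $Z$}\label{threefold}

We build $Z$ from $\bP^3$ by a blow-up, a small resolution and a blow-down. The last step contracts a quadric surface along one of its rulings. Contracting along the other ruling gives a projective variety, on which we will later measure slopes.

\subsection{The construction}

Let $Q\subset\bP^3$ be a smooth quadric, and let $f$ and $g$ be lines in its two rulings. Choose an integral curve $\Gamma\subset Q$ with
\[
\Gamma\cdot f=3,\qquad\Gamma\cdot g=6,
\]
whose only singularity is one node. To see that it exists, blow up a point of $Q$, with exceptional curve $e$. The class $6f+3g-2e$ has degrees $2$, $1$ and $4$ on the three $(-1)$-curves of this toric del Pezzo surface, so it is very ample. We take for $\Gamma$ the image of a general member.

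Let $P$ be the blow-up of $\bP^3$ along $\Gamma$. Write $D$ for the exceptional divisor, which is a $\bP^1$-bundle over $\Gamma$, write $H$ for the pullback of the hyperplane class, and let $Q'$ be the strict transform of $Q$. Near the node there are analytic coordinates in which $Q=\{z=0\}$ and $\Gamma=\{z=xy=0\}$. The two charts of the blow-up are $\{z=xys\}$ and $\{xy=zt\}$, and $Q'$ is the locus $s=0$ in the first. So $P$ is a normal projective variety with a single singular point $o$, which is an ordinary double point and does not lie on $Q'$.

The map $Q'\to Q$ is an isomorphism, $D|_{Q'}=\Gamma$, and $Q'\sim2H-D$. It follows that
\begin{equation}\label{normal}
Q'\cdot f=-1,\qquad Q'\cdot g=-4.
\end{equation}
Since $D$ is integral, the class group $\Cl(P)$ is free on $H$ and $D$, or equivalently on $H$ and $Q'$.

Let $Y\to P$ be one of the two analytic small resolutions of $o$, and let $C_0\cong\bP^1$ be its exceptional curve. We keep the same letters for divisors pulled back to $Y$. The criterion of Fujiki and Nakano \cite{FN} says that a smooth divisor in a complex manifold which is a projective bundle, with normal bundle $\sO(-1)$ on the fibers, is the exceptional divisor of the blow-up of a complex manifold along the base of the bundle. By (\ref{normal}), it applies to $Q'\subset Y$ with fibers the lines of class $f$.

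\begin{definition}
Let $\pi\colon Y\to Z$ be this blow-down, and let $C=\pi(Q')\cong\bP^1$. We regard $C_0$ as a curve in $Z$, and we set
\[
U=Z\setminus(C\cup C_0)=P\setminus(Q'\cup\{o\}).
\]
\end{definition}

The compact manifold $Z$ is bimeromorphic to $\bP^3$, so it is a smooth proper rational algebraic space.

\subsection{Line bundles and cohomology}

\begin{lemma}\label{cohomology}
The group $\Pic Z=H^2(Z,\bZ)$ is infinite cyclic, generated by the line bundle $\sL$ of an effective divisor, and $H^1(Z,\bZ)=0$. The class $\ell=c_1(\sL)$ satisfies
\[
\ell\cdot C=-3,\qquad\ell\cdot C_0=0,\qquad\ell^2=0\ \text{ in }H^4(Z,\bQ).
\]
\end{lemma}

\begin{proof}
The cohomology of the structure sheaf is a bimeromorphic invariant of compact manifolds, so $H^1(Z,\sO)=H^2(Z,\sO)=0$. The exponential sequence gives $H^1(Z,\bZ)=0$ and $H^2(Z,\bZ)=\Pic Z$. The complement of $U$ in $Z$ has codimension two, so
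\[
\Pic Z=\Pic U=\Cl(P)/\bZ Q'=\bZ H.
\]
Let $\sL$ be the generator corresponding to $H$. The class $L=\pi^*\ell$ differs from $H$ by a multiple of $Q'$ and has degree zero on $f$. Hence $L=H+Q'$. Therefore $\ell\cdot C=L\cdot g=-3$. Also $\ell\cdot C_0=0$, since $L$ is pulled back from $P$.

Because $\pi$ maps $Q'$ to a curve, $L^2\cdot Q'=0$. Moreover $L\cdot H^2=1+2=3$, and $H\cdot Q'=f+g$. Thus
\[
\ell^3=L^2\cdot H=L\cdot H^2+L\cdot(f+g)=3-3=0.
\]
Since $\ell$ spans $H^2(Z,\bQ)$, Poincar\'e duality gives $\ell^2=0$.
\end{proof}

In particular, $Z$ satisfies the hypotheses of Proposition \ref{obstruction}. Note also that the class of every nonzero effective divisor on $Z$ is a positive multiple of $\ell$.

\subsection{A projective model}

\begin{lemma}\label{model}
There is a birational morphism $P\to N$ onto a normal projective variety which maps $Q'$ onto a curve and identifies $P\setminus Q'$ with the complement of that curve. In particular, $U$ is an open subset of $N$ whose complement has codimension two.
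\end{lemma}

\begin{proof}
Multiplication by the equation of $Q$ gives an exact sequence
\[
0\to\sO_{\bP^3}(4)\to I_\Gamma(6)\to\sO_Q(6)(-\Gamma)\to0.
\]
The last sheaf has degrees $3$ and $0$ on the two rulings. So both outer terms are globally generated, and since $H^1(\sO_{\bP^3}(4))=0$, so is $I_\Gamma(6)$. Hence the class
\[
A=6H-D=4H+Q'
\]
is base point free. Let $P\to N$ be the Stein factorization of the morphism it defines.

A curve not contained in $Q'$ has nonnegative degree on both $H$ and $Q'$. If its degree on $H$ is zero, then it is a fiber of $D\to\Gamma$, and its degree on $Q'$ is one. So all contracted curves lie in $Q'$. There $A\cdot f=3$ and $A\cdot g=0$, so the contracted curves are exactly the lines of class $g$. The lemma follows from Zariski's main theorem.
\end{proof}

We fix a very ample line bundle $\sO_N(1)$. Let $\widehat P$ be the blow-up of $P$ at $o$. It is a smooth projective variety, and it is also the blow-up of $Y$ along $C_0$. So it maps to both $N$ and $Z$, and both maps are isomorphisms over $U$.

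\section{Vector bundles on $Z$}\label{bundles}

Given a vector bundle on $Z$, we choose a surface adapted to it and estimate the second Chern character there. The polarization available on this surface is only nef and big, so we begin with the form of the Bogomolov inequality that we need.

\subsection{The Bogomolov inequality for a nef class}

Let $G$ be a torsion free sheaf of rank $r$ on a smooth projective surface, slope stable for an ample class. The Bogomolov inequality says that $2\ch_2(G)\leq c_1(G)^2/r$ \cite[Theorem 3.4.1]{HL}. Suppose that equality holds. The inequality for the double dual shows that $G$ is locally free. By Donaldson's theorem $G$ has a Hermite--Einstein metric \cite{Donaldson}, and equality forces this metric to be projectively flat \cite[Chapter IV, \S4]{Kobayashi}. Then $\End G$ is unitary flat. Hence the pullback of $G$ to any smooth projective curve is semistable.

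\begin{lemma}\label{bogomolov}
Let $B$ be a nef divisor with $B^2>0$ on a smooth projective surface $S$. Let $G$ be a torsion free sheaf of rank $r$ which is slope semistable with respect to $B$. Then
\[
2\ch_2(G)\leq c_1(G)^2/r.
\]
If equality holds, then $G$ is locally free and its pullback to any smooth projective curve is semistable.
\end{lemma}

\begin{proof}
Choose a filtration of $G$ whose quotients $G_a$ are torsion free, $B$-stable and of the same slope as $G$. Let $r_a$ be their ranks, and let $H_0$ be an ample divisor. The $H_0$-slopes of subsheaves of $G_a$ are bounded above. The $B$-slope of a nonzero subsheaf of smaller rank is less than that of $G_a$ by at least $1/r^2$. Hence $G_a$ is stable for the ample divisor $kB+H_0$ when $k$ is large.

Write $c_1(G_a)=r_a\big(c_1(G)/r+\eta_a\big)$. Then $\sum r_a\eta_a=0$ and $\eta_a\cdot B=0$. By the Hodge index theorem, $\eta_a^2\leq0$, with equality only if $\eta_a$ is numerically trivial. Therefore
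\[
2\ch_2(G)\leq\sum_a\frac{c_1(G_a)^2}{r_a}=\frac{c_1(G)^2}{r}+\sum_ar_a\eta_a^2\leq\frac{c_1(G)^2}{r}.
\]
If equality holds, then every $G_a$ is locally free and semistable on every curve. On a given curve they all have the same slope, since the $\eta_a$ are numerically trivial. So $G$ is locally free and semistable on every curve as well.
\end{proof}

\subsection{The inequality on $Z$}

The following statement contains Proposition \ref{intro inequality}.

\begin{proposition}\label{inequality}
Let $E$ be a vector bundle on $Z$. There is a morphism $j\colon S\to Z$ from a smooth projective surface such that $j_*[S]$ is a positive multiple of $\ell$ and
\[
\int_S\ch_2(j^*E)\leq0.
\]
If equality holds, then $E|_{C_0}$ is trivial.
\end{proposition}

\begin{proof}
\emph{The filtration.} Extend $E|_U$ to a reflexive sheaf $\overline E$ on $N$, and let
\[
0=\overline E_0\subset\overline E_1\subset\dots\subset\overline E_m=\overline E
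\]
be its Harder--Narasimhan filtration with respect to $\sO_N(1)$. Let $r_i$ be the rank of $\overline E_i/\overline E_{i-1}$. Write the determinant of this quotient on $U$ as $\sL^{r_i\mu_i}|_U$, with $\mu_i\in\bQ$. Since $\sL|_U$ is the class of a nonzero effective divisor, it has positive degree on $N$, and so
\[
\mu_1>\dots>\mu_m.
\]
Put $\rho_i=r_1+\dots+r_i$ and $d_i=r_1\mu_1+\dots+r_i\mu_i$. The inclusion of $\overline E_i$ gives a map of vector bundles
\begin{equation}\label{plucker}
\sL^{d_i}\longrightarrow\Lambda^{\rho_i}E
\end{equation}
on $U$. It extends to all of $Z$, because $Z\setminus U$ has codimension two. There is a closed subset $T\subset N$ of dimension at most one, containing $N\setminus U$, outside of which the filtration is a filtration by subbundles. The map (\ref{plucker}) vanishes nowhere on $N\setminus T$.

\emph{The surface.} Flenner's theorem says that, in characteristic zero, a slope semistable sheaf on a normal projective variety stays semistable on a general complete intersection curve of large degree \cite[Theorem 7.1.1]{HL}. So for large $k$, the base curve $B$ of a general pencil in $|\sO_N(k)|$ is smooth and connected, it avoids $T$, and every $\overline E_i/\overline E_{i-1}$ is semistable on $B$.

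Let $S_0$ be the member of the pencil which passes through $o$. It is a general member of the linear system of divisors through $o$, whose only base point is $o$. Hence $S_0\cap T$ is finite. By Bertini's theorems, $S_0$ is irreducible and $S_0\cap U$ is smooth. Let $S$ be a projective resolution of the strict transform of $S_0$ in $\widehat P$ which is an isomorphism over $U$. We obtain morphisms
\[
\sigma\colon S\to S_0,\qquad j\colon S\to Z.
\]
The curve $B$ lifts to a divisor on $S$ of class $\sigma^*\sO_N(k)$, so $B$ is nef and $B^2>0$.

Call a curve on $S$ \emph{exceptional} if $\sigma$ contracts it, and put $\lambda=j^*\ell$. An exceptional curve $e$ is mapped by $j$ into $C\cup C_0$. By Lemma \ref{cohomology},
\begin{equation}\label{signs}
\lambda^2=0,\qquad\lambda\cdot e\leq0,\qquad B\cdot e=0.
\end{equation}
The map $j$ is birational onto an effective divisor of $Z$, so $j_*[S]$ is a positive multiple of $\ell$. This divisor meets $C_0$, because $o\in S_0$, and it has degree zero on $C_0$. It must therefore contain $C_0$. Thus some irreducible curve on $S$ maps onto $C_0$. Let $C_0'$ be its normalization.

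\emph{The estimate.} Let $V=j^*E$, and let $V_i\subset V$ be the saturated subsheaf which agrees with the pullback of $\overline E_i$ outside $\sigma^{-1}(T)$. The map $\det V_i\to\Lambda^{\rho_i}V$ vanishes at only finitely many points. So the pullback of (\ref{plucker}) factors through it, by a map $j^*\sL^{d_i}\to\det V_i$ which is an isomorphism outside $\sigma^{-1}(T)$. Hence
\[
c_1(V_i)=d_i\lambda+e_i,
\]
where $e_i$ is an \emph{effective} sum of exceptional curves and $e_0=e_m=0$.

The quotient $G_i=V_i/V_{i-1}$ is torsion free. It is locally free near $B$ and semistable on $B$, so it is slope semistable with respect to $B$. Its first Chern class is $r_i\mu_i\lambda+(e_i-e_{i-1})$. Lemma \ref{bogomolov}, the identity $\lambda^2=0$, and summation by parts give
\begin{align*}
2\ch_2(V)&\leq\sum_{i=1}^m\frac{c_1(G_i)^2}{r_i}\\
&=2\sum_{i=1}^{m-1}(\mu_i-\mu_{i+1})\,\lambda\cdot e_i+\sum_{i=1}^m\frac{(e_i-e_{i-1})^2}{r_i}.
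\end{align*}
In the last line, each term of the first sum is nonpositive by (\ref{signs}). Each term of the second is nonpositive by (\ref{signs}) and the Hodge index theorem. This proves the inequality.

\emph{The case of equality.} Suppose that $\ch_2(V)=0$. Then each $e_i-e_{i-1}$ is numerically trivial, and equality holds in Lemma \ref{bogomolov} for each $G_i$. So $G_i$ is locally free, and its pullback to $C_0'$ is semistable of degree $r_i\mu_i\,\lambda\cdot C_0'=0$. It follows that the pullback of $E$ to $C_0'$ is semistable of degree zero. As $C_0'\to C_0$ is finite and surjective, $E|_{C_0}$ is semistable of degree zero. Since $C_0\cong\bP^1$, it is trivial.
\end{proof}

\begin{example}
The canonical class of $Y$ is $-4H+D=-2H-Q'$, so $c_1(Z)=2\ell$. Riemann--Roch gives $c_1(Z)c_2(Z)=24$, and hence $\ch_2(T_Z)\cdot\ell=-12$. The inequality is strict, as it has to be, since $T_Z|_{C_0}\cong\sO(2)\oplus\sO(-1)^2$.
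\end{example}

\subsection{Consequences for the symmetric square}

\begin{proof}[Proof of Theorem \ref{main}, parts (1)--(3)]
Part (1) was explained at the beginning of \S\ref{squares}. Choose a point $z\in Z(\bC)$ outside $C_0$. The curve $C_0\times\{z\}$ is disjoint from its image under $\iota$. So $q$ maps it isomorphically onto a curve $C_1$ in the smooth locus of $X$.

Let $\sF$ be a vector bundle on $X$, and let $E$ be the restriction of $q^*\sF$ to $Z\times\{z\}$. By Lemma \ref{cohomology} and Proposition \ref{obstruction}, equality holds for $E$ in Proposition \ref{inequality}. Therefore $\sF|_{C_1}\cong E|_{C_0}$ is trivial, which is part (2).

For $x\in C_1$, the ideal sheaf $I_x$ surjects onto $\sO_{C_1}(-x)$. A surjection $\sF\to I_x$ would thus give a surjection from a trivial bundle on $\bP^1$ onto $\sO(-1)$. This is impossible, which proves part (3).
\end{proof}

The same curve shows that vector bundles are insufficient even in the derived category.

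\begin{cor}
For $x\in C_1$, the skyscraper sheaf $\sO_x$ is a perfect complex on $X$ which does not lie in the thick subcategory generated by vector bundles.
\end{cor}

\begin{proof}
It is perfect because $x$ is a smooth point. The derived restriction to $C_1$ of any object of that thick subcategory lies in the thick subcategory generated by $\sO_{\bP^1}$. The latter consists of finite sums of shifts of $\sO_{\bP^1}$. But the derived restriction of $\sO_x$ is nonzero and is supported at a point.
\end{proof}

\begin{question}
Lemma \ref{atiyah} uses that the fixed locus of the involution has dimension at least two. Does every separated algebraic space with isolated quotient singularities have the resolution property?
\end{question}

\section{Vector bundles on the quotient stack}\label{stack}

It remains to show that no such obstruction exists on $[(Z\times Z)/C_2]$. Bundles of jets were used in \cite[Theorem 2.18]{EHKV} and \cite[Theorem 1.2]{Totaro} to remove stabilizers from orbifolds. We use them to pass from an algebraic space to a quasi-affine scheme.

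\subsection{Higher order frames}

Let $M$ be a smooth separated algebraic space of pure dimension $n\geq2$. For a $\bC$-algebra $R$ and $r\geq1$, put $R_r=R[t_1,\dots,t_n]/(t)^{r+1}$, where $(t)=(t_1,\dots,t_n)$.

\begin{definition}
An \emph{$r$-frame} of $M$ over $R$ is a morphism $\Spec R_r\to M$ which induces an isomorphism on tangent spaces along $t=0$.
\end{definition}

The $r$-frames form an algebraic space $\Fr_r(M)$. It is a torsor over $M$ under the affine algebraic group $G_r$ of automorphisms of $\bC_r$. By a \emph{chart} we mean an affine scheme $W$, \'etale over $M$, together with an \'etale map $w\colon W\to\bA^n$. Frames lift uniquely along \'etale maps, so $\Fr_r(M)\times_MW=\Fr_r(W)\cong W\times G_r$. In particular, the truncation maps between frame spaces are affine and surjective.

We will need to divide jets by a pair of functions without a common factor. The following lemma bounds the resulting loss of precision.

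\begin{lemma}\label{division}
Let $R=\bC[[\varpi]]$, with fraction field $K$, and let $d\leq r$. Let $a_1,a_2$ be elements of $A=R[u,v]/(u,v)^{r+1}$ such that $\dim_\bC A/(\varpi,a_1,a_2)\leq d$. Suppose that $b\in A\otimes_RK$ satisfies $a_1b,\,a_2b\in A$. Then the homogeneous components of $b$ of degree at most $r-d$ have coefficients in $R$.
\end{lemma}

\begin{proof}
By Nakayama's lemma there is a surjection of $R$-modules $R^d\to A/(a_1,a_2)$. The forms of degree $d$ are a free module $R^{d+1}$, and its map to $A/(a_1,a_2)$ lifts to a map $R^{d+1}\to R^d$. The kernel of the lift is nonzero and saturated. So the ideal $(a_1,a_2)$ contains a form $h$ of degree $d$ which is nonzero modulo $\varpi$. Then $hb\in A$. If $b_k$ is the component of $b$ of degree $k\leq r-d$, then $hb_k$ has coefficients in $R$. By Gauss's lemma, so does $b_k$.
\end{proof}

\subsection{A criterion for quasi-affineness}

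\begin{proposition}\label{frames}
Suppose that there is a morphism $\phi\colon M\to\bA^k$ which is unramified outside a closed subset of codimension at least two. Then $\Fr_r(M)$ is a quasi-affine scheme for some $r$.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many charts $(W,w)$. On each of them the maximal minors of the matrix $\partial\phi/\partial w$ have no common zeros in codimension one. Choose $s_1$ and $s_2$ in the ideal which they generate, with no common zeros in codimension one.

\emph{The choice of $r$.} For a $d$-frame $p$ of $W$ over a field $\kappa$ and a linear map $\alpha\colon\kappa^2\to\kappa^n$, consider the condition
\begin{equation}\label{colength}
\dim_\kappa\ \kappa[u,v]\big/\big((s_1p\alpha,\ s_2p\alpha)+(u,v)^{d+1}\big)\leq d.
\end{equation}
It is open in $(p,\alpha)$. By Nakayama's lemma it implies, for any extension of $p$ to a formal frame, that $(s_1p\alpha,s_2p\alpha)$ has colength at most $d$ in $\kappa[[u,v]]$. So the formal frames whose truncation satisfies (\ref{colength}) for some $\alpha$ form an increasing sequence of open subsets of the affine scheme $\lim_d\Fr_d(W)$.

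These open subsets cover. Indeed, a formal frame over $\kappa$ identifies $\kappa[[t]]$ with a completed local ring of $W_\kappa$. The quotient of this ring by $(s_1,s_2)$ has dimension at most $n-2$, so it has finite length on a general plane. By quasi-compactness there is a single $d\geq1$ with the following property: for each of our charts and each $d$-frame $p$ over $\bC$, condition (\ref{colength}) holds for a dense open set of $\alpha$. We take $r=4d$.

\emph{Reduction to a local statement.} Let $J$ be the affine space of morphisms $\Spec\bC_r\to\bA^k$. Let $\tau$ denote truncation to order $2d$, and consider
\[
\psi\colon\Fr_r(M)\longrightarrow\Fr_{2d}(M)\times J,\qquad p\longmapsto(\tau p,\ \phi p).
\]
This morphism is affine, because $\tau$ is affine and $J$ is separated. Let $\Theta$ be its scheme-theoretic image. We will show that $\Theta\to J$ is quasi-finite at $\psi(p)$ for every $\bC$-point $p$.

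Granting this, $\psi$ factors through the open subspace $\Theta^0$ on which $\Theta\to J$ is quasi-finite. A separated quasi-finite morphism of algebraic spaces is quasi-affine, by Zariski's main theorem \cite[Th\'eor\`eme A.2]{LMB}. So $\Theta^0$ is a quasi-affine scheme. Since $\Fr_r(M)$ is affine over $\Theta^0$, it is one too.

The statement to be proved is \'etale local on $M$, so we assume that $M=W$ is a chart. Fix $p$, and let $(y,\phi p)$ be any $\bC$-point of $\Theta$ over $\phi p$. We must show that $y=\tau p$ whenever $y$ lies in a suitable neighborhood of $\tau p$.

\emph{Extending $y$ to order $3d$.} Let $R$ and $K$ be as in Lemma \ref{division}. The image of $\psi$ is constructible and dense in $\Theta$. Choosing a curve through $(y,\phi p)$, we find an $r$-frame $p'$ over $K$ such that $\tau p'$ and $\phi p'$ are defined over $R$ and reduce to $y$ and $\phi p$. Extend $\tau p'$ to an $r$-frame $p_0$ over $R$. The entries of
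\[
\delta=wp'-wp_0\in(K_r)^n
\]
lie in the ideal $(t)^{2d+1}$, whose square is zero. Hence
\[
\phi p'-\phi p_0=\frac{\partial\phi}{\partial w}(p_0)\,\delta.
\]
The left side has entries in $R_r$. By Cramer's rule, so do $s_1(p_0)\delta$ and $s_2(p_0)\delta$.

Suppose that some entry $b$ of $\delta$ has a homogeneous component of degree at most $3d$ which is not defined over $R$. Write this component as $\varpi^{-a}h$, where $a>0$ and $h$ is a form over $R$ with nonzero reduction $\bar h$. Choose $\alpha$ over $\bC$ such that (\ref{colength}) holds for the truncation of $y$ and $\bar h\alpha\neq0$. Then Lemma \ref{division}, applied to $s_1p_0\alpha$, $s_2p_0\alpha$ and $b\alpha$, gives a contradiction.

So $wp'$ is defined over $R$ to order $3d$. The base point of $p'$ is defined over $R$ and $w$ is \'etale, so $p'$ itself is defined over $R$ to order $3d$. Reducing modulo $\varpi$, we get a $3d$-frame $y'$ which extends $y$ and satisfies
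\begin{equation}\label{agree}
\phi y'\equiv\phi p\pmod{(t)^{3d+1}}.
\end{equation}

\emph{Comparing $y$ with $p$.} Let $x\in W$ be the base point of $p$. On an affine neighborhood $\Omega$ of $(x,x)$ in $W\times W$, the ideal of the diagonal is generated by the entries of $w(x_1)-w(x_2)$. On $\Omega$ we can therefore write
\[
\phi(x_1)-\phi(x_2)=\Phi(x_1,x_2)\big(w(x_1)-w(x_2)\big),
\]
where the matrix $\Phi$ restricts to $\partial\phi/\partial w$ on the diagonal. By (\ref{colength}), one of $s_1p$ and $s_2p$ is nonzero modulo $(t)^{d+1}$, and hence so is some maximal minor of $\Phi(p,p)$.

For $y$ in an open neighborhood of $\tau p$, the pair $(y,\tau p)$ maps into $\Omega$, and the same minor of $\Phi(y,\tau p)$ is nonzero modulo $(t)^{d+1}$. For such $y$, equation (\ref{agree}) and Cramer's rule show that $wy'-wp$ is killed in $\bC_{3d}$ by an element of order at most $d$. Hence $wy'\equiv wp$ modulo $(t)^{2d+1}$. Since this equation defines the diagonal in $\Omega$, we conclude that $y=\tau p$.
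\end{proof}

\subsection{The resolution property for the stack}

\begin{proof}[Proof of Theorem \ref{main}, part (4)]
The line bundle $\sO_N(1)|_U$ extends to a line bundle on $Z$, and its sections extend as well. Let $M\to Z$ be the complement of the zero section in the dual line bundle. A basis of $H^0(N,\sO_N(1))$ defines a morphism $\phi\colon M\to\bA^k$. Over $U$ it is a base change of the immersion $U\to\bP^{k-1}$, followed by an open immersion. So $\phi$ is unramified outside a subset of codimension two.

By Proposition \ref{frames}, $F=\Fr_r(M)$ is quasi-affine for some $r$. The action of $\mathbb{G}_m$ on $M$ induces an action on $F$ which commutes with that of $G_r$, and $Z=[F/G]$ for $G=\mathbb{G}_m\times G_r$. Therefore
\[
[(Z\times Z)/C_2]\cong\big[(F\times F)\big/\big((G\times G)\rtimes C_2\big)\big]
\]
is the quotient of a quasi-affine scheme by an affine algebraic group.

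Such a quotient has the resolution property \cite{Thomason}. Explicitly, an equivariant coherent sheaf on $F\times F$ is generated by its global sections. These form a union of finite dimensional representations, so one such representation $V$ generates the sheaf. Then $V\otimes\sO$ is an equivariant vector bundle which surjects onto it.
\end{proof}

\begin{thebibliography}{EHKV01}

\bibitem[AK11]{AK} D. Arapura and S.-J. Kang, \emph{K\"ahler--de Rham cohomology and Chern classes}, Comm. Algebra \textbf{39} (2011).

\bibitem[Art70]{Artin} M. Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. \textbf{91} (1970).

\bibitem[Ati57]{Atiyah} M. F. Atiyah, \emph{Complex analytic connections in fibre bundles}, Trans. Amer. Math. Soc. \textbf{85} (1957).

\bibitem[BS03]{BS} H. Brenner and S. Schr\"oer, \emph{Ample families, multihomogeneous spectra, and algebraization of formal schemes}, Pacific J. Math. \textbf{208} (2003).

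\bibitem[Don85]{Donaldson} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. \textbf{50} (1985).

\bibitem[EHKV01]{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001).

\bibitem[FN72]{FN} A. Fujiki and S. Nakano, \emph{Supplement to ``On the inverse of monoidal transformation''}, Publ. Res. Inst. Math. Sci. \textbf{7} (1971/72).

\bibitem[Gro12]{Gross} P. Gross, \emph{The resolution property of algebraic surfaces}, Compos. Math. \textbf{148} (2012), arXiv:1001.2206.

\bibitem[HL10]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[KM97]{KM} S. Keel and S. Mori, \emph{Quotients by groupoids}, Ann. of Math. \textbf{145} (1997).

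\bibitem[Kob87]{Kobayashi} S. Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem[Kol91]{Kollar} J. Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential Geometry \textbf{1} (1991).

\bibitem[LMB00]{LMB} G. Laumon and L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[Mat21]{Mathur} S. Mathur, \emph{The resolution property via Azumaya algebras}, J. Reine Angew. Math. \textbf{774} (2021), arXiv:1711.04871.

\bibitem[MS23]{MS} S. Mathur and S. Schr\"oer, \emph{The resolution property holds away from codimension three}, Trans. Amer. Math. Soc. \textbf{376} (2023), arXiv:2109.09623.

\bibitem[SV04]{SV} S. Schr\"oer and G. Vezzosi, \emph{Existence of vector bundles and global resolutions for singular surfaces}, Compos. Math. \textbf{140} (2004).

\bibitem[Tho87]{Thomason} R. W. Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. \textbf{65} (1987).

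\bibitem[Tot04]{Totaro} B. Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. \textbf{577} (2004), arXiv:math/0207210.

\bibitem[Voi02]{Voisin} C. Voisin, \emph{A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res. Not. (2002), no. 20.

\end{thebibliography}

\end{document}
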